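\documentclass[11pt]{amsart}
\usepackage{amssymb,a4wide}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Ub}{\mathbf U}
\newcommand{\Oc}{\mathcal O}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Bc}{\mathcal B}
\newcommand{\PB}{\mathrm{PB}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\hX}{\hat X}
\newtheorem{MainTheorem}{Theorem}
\newtheorem{MainCorollary}[MainTheorem]{Corollary}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Corollary}[Lemma]{Corollary}
\newtheorem{Definition}[Lemma]{Definition}
\theoremstyle{remark}
\newtheorem{Remark}[Lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Arithmeticity without unipotent elements]{Cyclic covers of the sphere with arbitrary exponents: arithmeticity without unipotent elements}
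\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The pure braid group acts on the primitive part of the cohomology of the curves $y^d=\prod_{i=1}^n(x-b_i)^{k_i}$. McMullen asked when the image is arithmetic. We prove that it is arithmetic for every choice of exponents once $n\geq C\log d\,\log\log d$, where $C$ is an absolute constant. In this bound, $d$ may be replaced by the largest exponent. The criteria of Venkataramana and of Menet and Nguyen need unipotent elements, whose existence is guaranteed only when $n$ is of the order of $d$. Our result includes infinitely many monodromy groups which are cocompact lattices of higher rank, and so have no non-trivial unipotent element.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Cyclic coverings and their monodromy groups}
Fix integers $d\geq3$ and $n\geq3$, and exponents $\kappa=(k_1,\dots,k_n)$ with $1\leq k_i\leq d-1$ and $\gcd(k_1,\dots,k_n,d)=1$. For distinct points $b_1,\dots,b_n\in\C$, let $\hX$ be the compact Riemann surface of the curve
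\[
y^d=\prod_{i=1}^n(x-b_i)^{k_i},
\]
and let $T$ be the deck transformation $y\mapsto e^{2\pi\imath/d}y$. Moving the points $b_i$ gives an action of the pure braid group $\PB_n$ on $H^1(\hX)$ which commutes with $T$.

We use the notation of Menet and Nguyen \cite{MN}. For a primitive $d$-th root of unity $q$, let $\rho_q$ be the action on the eigenspace $H^1(\hX)_q$. The sum $H^1(\hX)_d$ of these eigenspaces is defined over $\Q$, and $\rho_d$ is the action on this sum. It takes values in the group $\Sp(\hX,\Z)^T_d$ of integral symplectic automorphisms commuting with $T$. This group is a lattice in
\[
\Sp(\hX,\R)^T_d\simeq\prod_{\mathrm{Im}(q)>0}\mathrm U(r_q,s_q).
\]
We call $\rho_d(\PB_n)$ \emph{arithmetic} if it has finite index in $\Sp(\hX,\Z)^T_d$. The following case of a question of Griffiths and Schmid \cite{GS} was raised by McMullen \cite{McM}, and again in \cite[(Q2), (Q3)]{MN}.
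\begin{center}
For which $(\kappa,d)$ is $\rho_d(\PB_n)$ arithmetic, and for which is it thin?
\end{center}

Deligne and Mostow \cite{DM} found both arithmetic and thin examples with small $n$. A'Campo \cite{AC} settled the hyperelliptic case. Venkataramana \cite{V1,V2} proved arithmeticity when $n>2d$ and all $k_i$ are prime to $d$. Menet and Nguyen \cite{MN} proved it, under coprimality and rank conditions, when a proper non-empty subset of the exponents has sum divisible by $d$.

These criteria start from such a zero-sum subset, which produces unipotent elements. A zero-sum subset is guaranteed only when $n$ is about $d$. Moreover, if $k_1+\dots+k_n\leq d$, then one factor $\mathrm U(r_q,s_q)$ is compact, and $\Sp(\hX,\Z)^T_d$ has no non-trivial unipotent element at all. To our knowledge, the only infinite groups $\rho_d(\PB_n)$ known to be arithmetic in that situation come from the finite lists of Takeuchi \cite{Tak} and of Deligne and Mostow.

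\subsection{Statement of the results}
Our main result applies to all exponents, and replaces the linear bound by an essentially logarithmic one.

\begin{MainTheorem}\label{th:log}
There is an absolute constant $C$ with the following property. Put $B=\max(3,k_1,\dots,k_n)$. If
\[
n\geq C\log B\,\log\log B,
\]
then $\rho_d(\PB_n)$ is arithmetic. In particular, it is arithmetic for every $\kappa$ as soon as $n\geq C\log d\,\log\log d$.
\end{MainTheorem}

Thus a thin group can occur only if $d\geq\exp(cn/\log n)$, for an absolute $c>0$. Theorem~\ref{th:log} follows from a criterion in which equal sums take the place of zero sums.

\begin{MainTheorem}\label{th:blocks}
There is an absolute constant $m_0$ with the following property. Suppose that there are pairwise disjoint non-empty subsets $I_1,\dots,I_{m_0}$ of $\{1,\dots,n\}$ and an integer $s$ such that
\begin{itemize}
\item[(i)] $\sum_{i\in I_j}k_i\equiv s \pmod d$ for every $j$,
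\item[(ii)] $\gcd\bigl(d,\,s,\,\{k_i:\ i\notin I_1\cup\dots\cup I_{m_0}\}\bigr)=1$.
\end{itemize}
Then $\rho_d(\PB_n)$ is arithmetic.
\end{MainTheorem}

For instance, Theorem~\ref{th:blocks} applies when one exponent occurs $m_0$ times, whatever the other exponents are. It also applies to $\kappa=(1,2,\dots,n)$ for all $n>2m_0$ and all $d>n$.

\begin{MainCorollary}\label{cor:main}
Assume the hypothesis of Theorem~\ref{th:log} or of Theorem~\ref{th:blocks}.
\begin{itemize}
\item[(a)] If $k_1+\dots+k_n\leq d$, then $\rho_d(\PB_n)$ is a cocompact lattice in $\Sp(\hX,\R)^T_d$.
\item[(b)] The monodromy of the one-parameter family in which only $b_n$ moves (a Jordan--Pochhammer group) is also arithmetic.
\end{itemize}
\end{MainCorollary}

\begin{Remark}
We do not know whether an absolute bound on $n$ suffices for all $\kappa$, and we construct no new thin groups. If $k_i=2^{i-1}$ and $d\geq2^n$, then no two subsets have the same sum modulo $d$. So the bound of Theorem~\ref{th:log} is, up to the factor $\log\log d$ and a constant, the best that Theorem~\ref{th:blocks} can give.
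\end{Remark}

Several ingredients have precedents. Adding two vanishing cycles with unit intersection is basic to the theory of vanishing lattices \cite{Jan}. Our use of spare strands was suggested by the stabilization of Hurwitz tuples of Conway and Parker \cite[Appendix]{FV}, and by the use of ancillas in quantum circuits \cite{CW,GSe}. Proposition~\ref{prop:step} is an anisotropic analogue of an inductive lemma of Venkataramana \cite[\S2.1]{V2}, and its proof follows Kneser's method of approximation on quadrics \cite{Kn}. The use of sunflowers to find equal subset sums goes back to Erd\H os and S\'ark\"ozy \cite{ES}. For the related questions of Zariski closure and of reduction modulo primes, see \cite{MN,LLS,Nes}.

\subsection{Outline}
In \S\ref{sec:model} we give a matrix model for $\rho_q$, in which a set of branch points can be merged into a single one. In \S\ref{sec:up} we show that it is enough to find an arithmetic subgroup acting on one sufficiently indefinite subspace.

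The new method is in \S\ref{sec:roots} and \S\ref{sec:cost}, where many exponents are equal. We attach to each cyclotomic integer $x$ a \emph{cost}. It is the number of further strands needed to complete $(x,-x)$ to a vanishing cycle of a certain shape. Sums can be formed, at the price of increasing the cost. The key point is an exchange property (Proposition~\ref{prop:exchange}), which brings the cost down again whenever $x$ occurs in a suitable identity between sums of squares. The theorems of Lagrange, of Pourchet, and of Hsia, Kitaoka and Kneser provide enough such identities to keep the cost below an absolute constant.

In \S\ref{sec:proof} we deduce that the monodromy group contains a family of reflections which is stable under an arithmetic group, and we prove the theorems.

\section{A matrix model for the representation}\label{sec:model}

Fix a primitive $d$-th root of unity $q$. Put $K=\Q(q)$, $K^+=K\cap\R$ and $\Oc=\Z[q]$. Let $\Ub_d$ be the group of $d$-th roots of unity, and put $t_i=q^{k_i}\neq1$. For $x\in K$ we write $|x|^2=x\bar x$.

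\subsection{Crossings}
For $a,b\in K^n$ define
\[
\omega(a,b)=\sum_i\frac{a_i\bar b_i}{1-t_i}+\sum_{i>j}a_i\bar b_j .
\]
This form is skew-Hermitian on $V=\{a\in K^n:\sum a_i=0\}$. The vectors $g_i=(0,\dots,0,1,-1,0,\dots,0)$, with $1$ in position $i$, form a basis of $V$. We shall often use the following fact.
\begin{equation}\label{eq:orth}
\begin{gathered}
\text{If $b\in V$ is supported in an interval on which $a$ vanishes,}\\
\text{then }\omega(a,b)=\omega(b,a)=0.
\end{gathered}
\end{equation}

Consider the positions $i$ and $i+1$, and put $s=t_i$. The \emph{crossing} $\sigma=\sigma_i$ exchanges the parameters $t_i$ and $t_{i+1}$, and acts on the two coordinates by
\[
\sigma(a,b)=\bigl(sb,\ a+(1-s)b\bigr).
\]
Direct computation shows that crossings satisfy the braid relations, preserve the sum of the coordinates, and preserve $\omega$ when the parameters are exchanged as stated. It also gives
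\begin{align}
\sigma_i^2(x)&=x-(1-t_i)(1-t_{i+1})\,\omega(x,g_i)\,g_i,\label{eq:full}\\
\sigma_i(x)&=x-(1-t_i)\,\omega(x,g_i)\,g_i\qquad\text{if }t_i=t_{i+1}.\label{eq:half}
\end{align}
Let $\Gamma$ be the image of $\PB_n$ in $\mathrm{GL}(V)$; this is the reduced Gassner representation. Let $\hat\Gamma$ be the image of the group of braids which preserve the sequence $(t_i)$. Both groups preserve $V\cap\Oc^n$, and $\Gamma$ has finite index in $\hat\Gamma$. Permuting the parameters does not change $(V,\omega,\Gamma)$ up to isomorphism.

Suppose that $t_1\cdots t_n\neq1$. By \cite[Theorems 2.1, 2.2 and 2.5]{MN}, the space $H^1(\hX)_q$ has a basis $g_1,\dots,g_{n-1}$ in which the intersection form is $-\imath|1-q|^2\omega$. The standard generator $\alpha_{i,j}$ of $\PB_n$ acts by
\[
x\mapsto x-(1-t_i)(1-t_j)\,\omega(x,g^*_{i,j})\,g^*_{i,j},\qquad g^*_{i,j}=g_i+\sum_{l=i+1}^{j-1}\bar t_{i+1}\cdots\bar t_l\,g_l .
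\]
Since $g^*_{i,j}=\sigma_{j-1}^{-1}\cdots\sigma_{i+1}^{-1}g_i$, formula \eqref{eq:full} identifies $\rho_q(\PB_n)$ with $\Gamma$. Up to a common scalar the classes $g_i$ are defined over $K$, and $\rho_d$ is obtained from $\rho_q$ by restriction of scalars. The determinant of an integral unitary matrix is a root of unity, by Kronecker's theorem. Hence \emph{$\rho_d(\PB_n)$ is arithmetic if and only if $\Gamma$ contains an arithmetic subgroup of the $K^+$-group $\SU(V)$.}

\subsection{Large subspaces}
A skew-Hermitian form becomes Hermitian after multiplication by an imaginary scalar. So it has a Witt index at each embedding $\tau\colon K\to\C$.

\begin{Definition}
A non-degenerate skew-Hermitian $K$-space $U$ is \emph{large} if its Witt index at some embedding is at least $4$. A group of unitary maps of a non-degenerate space containing $U$ is \emph{full on $U$} if it contains an arithmetic subgroup of $\SU(U)$, extended by the identity on $U^\perp$.
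\end{Definition}

Fullness is inherited by subgroups of finite index.

\begin{Lemma}\label{lm:large}
If $n\geq30$ and $t_1\cdots t_n\neq1$, then $V$ is large.
\end{Lemma}
\begin{proof}
Write $\tau(t_i)=e^{-2\pi\imath\mu_i}$ with $0<\mu_i<1$. By \cite[Theorem 2.1]{MN}, the form is non-degenerate, with signature
\begin{equation}\label{eq:sign}
\textstyle\bigl(\lfloor\sum\mu_i\rfloor,\ \lfloor n-\sum\mu_i\rfloor\bigr).
\end{equation}
Since $1-t_i$ is a non-zero algebraic integer, the mean of $|1-\tau(t_i)|$ over all $\tau$ is at least $1$. Hence for some $\tau$ we have $n\leq\sum|1-\tau(t_i)|\leq2\pi\sum\min(\mu_i,1-\mu_i)$. As $30/2\pi>4$, the lemma follows.
\end{proof}

\subsection{Merging two strands}
Let two adjacent parameters $s,s'$ satisfy $ss'\neq1$. Replace them by the single parameter $ss'$, and let $V',\Gamma'$ be the resulting space and group.

\begin{Lemma}\label{lm:merge}
Assume that $t_1\cdots t_n\neq1$. If $\Gamma'$ is full on a large subspace of $V'$, then $\Gamma$ is full on a large subspace of $V$.
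\end{Lemma}
\begin{proof}
Put $p=\bigl(s'(1-s),\,1-s'\bigr)/(1-ss')$, and let $g=(1,-1)$ in the same two positions. The coordinates of $p$ have sum $1$, and $\omega(p,g)=0$, $\omega(p,p)=1/(1-ss')$. So replacing the merged coordinate $a$ by $ap$ gives an isometry $\iota$ of $V'$ onto $g^\perp$.

Crossing the two strands together with a strand of parameter $u$, on their left or on their right, gives
\begin{align*}
(a;\,b_1,b_2)&\mapsto\bigl(ub_1,ub_2;\ a+(1-u)(b_1+b_2)\bigr),\\
(a_1,a_2;\,b)&\mapsto\bigl(ss'b;\ (a_1,a_2)+(1-ss')\,b\,p\bigr).
\end{align*}
Therefore a pure braid with the merged strand doubled acts on $\iota(V')$ as the original braid, and multiplies $g$ by an element of $\Ub_d$. Thus $\Gamma$ contains a finite index subgroup of $\Gamma'$, extended by the identity on $g$.
\end{proof}

\section{Enlarging an arithmetic subgroup}\label{sec:up}

\subsection{Results on unitary groups}
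Let $U$ be a non-degenerate skew-Hermitian $K$-space. Fix a real place $\nu_0$ of $K^+$, and let $\A$ be the ring of adeles of $K^+$ with the factor $\nu_0$ omitted. We use three known theorems.
\begin{itemize}
\item[(A)] \emph{Strong approximation} \cite[Theorem 7.12]{PlR}. If $U$ is indefinite at $\nu_0$, then $\SU(U)(K^+)$ is dense in $\SU(U)(\A)$.
\item[(B)] \emph{Congruence subgroup property.} If $U$ is large, then every arithmetic subgroup of $\SU(U)$ is a congruence subgroup. Indeed, the group of rational points is simple modulo its center, and the congruence kernel is central by work of Rapinchuk and Tomanov; see \cite[Chapter 9]{PlR}. The kernel is then trivial by \cite[Theorems 2 and 3]{PrR}. No isotropy over $K$ is needed.
\item[(C)] \emph{Normal subgroup theorem} \cite[Chapter IV]{Mar}. If $U$ is large, then an infinite normal subgroup of an arithmetic subgroup of $\SU(U)$ has finite index.
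\end{itemize}

\begin{Lemma}\label{lm:sa}
Assume that $U$ has Witt index at least $2$ at $\nu_0$. Let $\Kc$ be an open subgroup of $\SU(U)(\A)$, and let $z\in U\otimes_{K^+}\A$ satisfy $\omega(z,z)\in K^*$. Then $\Kc z$ contains a vector of $U$, and any two such vectors are equivalent under $\SU(U)(K^+)\cap\Kc$.
\end{Lemma}
\begin{proof}
The Hasse--Minkowski theorem gives $z_0\in U$ with $\omega(z_0,z_0)=\omega(z,z)$. By Witt's theorem, in its integral form at almost all places, $z=hz_0$ with $h\in\SU(U)(\A)$. By (A) the coset $\Kc h$ contains a rational element, which proves the first assertion.

If $z_1,z_2\in\Kc z$ are rational, then $z_2=h_0z_1$ with $h_0$ rational. The set $h_0^{-1}\Kc$ meets $\SU(z_1^\perp)(\A)$ in a non-empty open set. By (A), this open set contains a rational element $h_1$. Then $h_0h_1\in\Kc$ maps $z_1$ to $z_2$.
\end{proof}

\subsection{Adding one dimension}

\begin{Proposition}\label{prop:step}
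Let $U=Ka\oplus a^\perp$ be non-degenerate, with $a^\perp$ large. Let $\Delta$ be a group of unitary maps of $U$ which preserves an $\Oc$-lattice $\Lc$ and is full on $a^\perp$. Assume that $\Delta$ contains a map $r(x)=x+\eta\,\omega(x,v)v$, where $\eta\neq0$ and the components of $v$ in $Ka$ and in $a^\perp$ are both non-isotropic. Then $\Delta$ is full on $U$.
\end{Proposition}

\begin{proof}
Put $b=r(a)$. The plane spanned by $a$ and $b$ is spanned by the two components of $v$, so it is non-degenerate. Let $U_0$ be its orthogonal complement, and fix a non-isotropic $e\in U_0$. Choose $\nu_0$ so that $a^\perp$ has Witt index at least $4$ at $\nu_0$. Then (A) and Lemma~\ref{lm:sa} apply to every non-degenerate subspace of codimension at most $2$.

Put $G=\SU(U)$ and $\Delta_1=\Delta\cap G$, and let $G_a,G_b$ be the stabilizers of $a,b$ in $G$. The group $\Delta$ is also full on $b^\perp=r(a^\perp)$. By (B), $\Delta_1$ contains the rational points of open subgroups $\Kc_a=\prod\Kc_{a,\nu}$ of $G_a(\A)$ and $\Kc_b=\prod\Kc_{b,\nu}$ of $G_b(\A)$.

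Choose a finite set $\Sigma\not\ni\nu_0$ of places of $K^+$, containing the other real places and at least one finite place, such that at every finite $\nu\notin\Sigma$:
\begin{itemize}
\item $\nu$ is odd and unramified in $K$, and $\Lc_\nu$ is unimodular and contains $a,b,e$;
\item $\omega(a,a)$, $\omega(e,e)$ and the Gram determinant of $(a,b)$ are units;
\item $\Kc_{a,\nu}$ and $\Kc_{b,\nu}$ are the full stabilizers of $\Lc_\nu$ in $G_a(K^+_\nu)$ and $G_b(K^+_\nu)$.
\end{itemize}

\emph{Step 1: the closure of $\Delta_1$.}
Let $X$ be the $K^+$-variety $\{x:\omega(x,x)=\omega(a,a)\}=G/G_a$. For $x\in X$, let $x^\flat$ be the component of $x$ in $a^\perp$. Let $y_1$ be the vector of the plane $\langle a,b\rangle$ defined by
\[
\omega(y_1,a)=\omega(x,a),\qquad\omega(y_1,b)=\omega(a,b),
\]
and put $\delta(x)=\omega(a,a)-\omega(y_1,y_1)$. This is a non-constant function of $\omega(x,a)$. Call $x$ \emph{generic} if $\delta(x)$, $\omega(x^\flat,x^\flat)$ and $|\omega(x,e)|^2$ are non-zero. Generic points form a dense Zariski open subset of $X$.

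If $x$ is generic and $y_0\in U_0$ satisfies $\omega(y_0,y_0)=\delta(x)$, then $y_1+y_0\in G_ax\cap G_ba$ by Witt's theorem. So $G_aG_ba$ is Zariski dense in $X$, and $G_aG_bG_a$ is Zariski dense in $G$. A dominant morphism in characteristic zero is generically a submersion. Hence, for $\nu\in\Sigma$, the set $\Kc_{a,\nu}\Kc_{b,\nu}a$ contains a non-empty open set $\Omega_\nu\subset X(K^+_\nu)$ of generic points, and $\Kc_{a,\nu}\Kc_{b,\nu}\Kc_{a,\nu}$ has non-empty interior.

By (A), the closure $\bar\Delta$ of $\Delta_1$ in $\prod_{\nu\in\Sigma}G(K^+_\nu)$ contains all the groups $\Kc_{a,\nu}$ and $\Kc_{b,\nu}$ with $\nu\in\Sigma$. So $\bar\Delta$ is open, and it contains the real factors, which are connected. Thus
\[
\Lambda=\{h\in G(K^+):\ h\Lc=\Lc,\ h\in\bar\Delta\}
\]
is an arithmetic group containing $\Delta_1$. Since $\Delta_1\cap G_a$ has finite index in $\Lambda\cap G_a$, it is enough to show that every $x\in\Lambda a$ lies in $\Delta_1a$. The orbit $\Delta_1x$ is dense in $\bar\Delta a$. So we may assume that $x\in\Omega_\nu$ for all $\nu\in\Sigma$.

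\emph{Step 2: making $x^\flat$ primitive outside $\Sigma$.}
Call a vector of $\Lc_\nu$ primitive if it is non-zero modulo each prime of $K$ above $\nu$. The vector $x^\flat$ is primitive at each finite $\nu\notin\Sigma$ where $\omega(x,e)$ is a unit. Let $\Sigma'$ be the finite set of the remaining finite places outside $\Sigma$, and put $H=\SU(\langle b,e\rangle^\perp)\subset G_b$.

Let $\nu\in\Sigma'$, and let $\bar H$ be the finite group of points of $H$ over the residue field. It is perfect, so it has no subgroup of index $2$. Modulo a prime $\mathfrak p$ above $\nu$, the elements of $\bar H$ which send $x$ into the line of $a$ form either the empty set or a coset of the stabilizer of that line. This stabilizer is a proper subgroup, because the component of $a$ in $\langle b,e\rangle^\perp$ is non-zero modulo $\mathfrak p$. There are at most two primes $\mathfrak p$, so these cosets do not cover $\bar H$. Hence $(h_\nu x)^\flat$ is primitive for some integral $h_\nu\in H(K^+_\nu)$.

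By (A), some $h\in H(K^+)\cap\Kc_b$ is close to $h_\nu$ for $\nu\in\Sigma'$ and close to $1$ for $\nu\in\Sigma$. Replace $x$ by $hx$. This does not change $\omega(x,e)$. So we still have $x\in\Omega_\nu$ for $\nu\in\Sigma$, and $x^\flat$ is now primitive at every finite $\nu\notin\Sigma$.

\emph{Step 3: joining $x$ to $a$.}
We claim that for each $\nu\neq\nu_0$ there is a vector $y_\nu\in\Kc_{a,\nu}x\cap\Kc_{b,\nu}a$. For $\nu\in\Sigma$, this holds by the choice of $\Omega_\nu$.

For $\nu\notin\Sigma$, the unimodular lattice cut out by $U_0$ in $\Lc_\nu$ contains a hyperbolic plane. So it has a primitive vector $y_0$ with $\omega(y_0,y_0)=\delta(x)$. Put $y_\nu=y_1+y_0$. The components of $y_\nu$ and $x$ in $a^\perp$ are primitive and have the same norm, and so do the components of $y_\nu$ and $a$ in $b^\perp$. The claim follows from Witt's theorem for unimodular lattices.

The adelic vector $y=(y_\nu)$ has the form $y_1+z$, with $z\in U_0\otimes\A$ and $\omega(z,z)=\delta(x)\neq0$. By Lemma~\ref{lm:sa} for $U_0$ and $\Kc_a\cap\Kc_b$, we may take $y$ rational. The same lemma for $a^\perp$ gives $y\in\Delta_1x$, and for $b^\perp$ it gives $y\in\Delta_1a$.
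\end{proof}

\begin{Corollary}\label{cor:up}
Assume that $t_1\cdots t_n\neq1$ and that the $t_i$ generate $\Ub_d$. If $\Gamma$ is full on a large subspace $U\subset V$, then $\Gamma$ is full on $V$.
\end{Corollary}
\begin{proof}
Suppose that $U\neq V$, and work at an embedding where $U$ is indefinite. By \eqref{eq:sign} we have $1<\sum\mu_i<n-1$. Under this condition, \cite[Theorem 5.1]{MN} states that the Zariski closure of $\Gamma$ contains the special unitary group of $V\otimes\C$.

The orbit of $g_1$ under this group consists of all non-zero vectors with the same norm as $g_1$. Since $U$ is indefinite, it contains a vector whose components in $U$ and $U^\perp$ are both non-isotropic. By density, some $v=\gamma g_1$ with $\gamma\in\Gamma$ has the same property. Let $a$ be the component of $v$ in $U^\perp$. Apply Proposition~\ref{prop:step} to the space $Ka\oplus U$, to the group of elements of $\Gamma$ acting trivially on its orthogonal complement, and to $r=\gamma\sigma_1^2\gamma^{-1}$. We find that $\Gamma$ is full on $Ka\oplus U$, and we conclude by induction.
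\end{proof}

\section{Roots and frames}\label{sec:roots}

From here to the end of \S\ref{ss:reflections} we assume, for some $m\geq30$, that
\begin{equation}\label{eq:hyp}
t_1=\dots=t_m=t,\quad t^{30}\neq1,\quad t_1\cdots t_n\neq1,\quad\langle t_{m+1},\dots,t_n\rangle=\Ub_d.
\end{equation}
Put $\lambda=1-t$.

\subsection{Words and roots}
A \emph{root} is a vector of the orbit $\hat\Gamma g_1$. For a root $v$ we have $\omega(v,v)=(1+t)/\lambda\neq0$. By \eqref{eq:half}, the group $\hat\Gamma$ contains the reflection $r_v$ and its inverse, given by
\begin{equation}\label{eq:refl}
r_v(x)=x-\lambda\,\omega(x,v)\,v,\qquad r_v^{-1}(x)=x-\bar t\lambda\,\omega(x,v)\,v .
\end{equation}

A \emph{word} $Z$ is a sequence of elements of $\Oc$, its \emph{letters}, of length $|Z|\leq m$. We regard it as a vector by appending zeros. A \emph{subword} consists of consecutive letters. A word is \emph{balanced} if its letters have sum zero. For $x\in\Oc$ we write $[x]=(x,-x)$.

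\medskip
\noindent\textbf{Convention on lengths.} Each statement of this section is proved using words whose length is bounded in terms of the lengths and costs (defined below) in its hypotheses. The statement is made under the proviso that $m$ exceeds this bound. In all applications, these lengths and costs are bounded by absolute constants which do not involve $m$. So all applications are valid for $m\geq m_1$, where $m_1\geq30$ is one absolute constant. The number of operations is unbounded, but the length of the words is bounded.

\begin{Lemma}\label{lm:moves}
The following operations take roots to roots:
\begin{itemize}
\item[(i)] applying $\sigma^{\pm1}$ to two consecutive letters, and inserting or deleting a zero letter;
\item[(ii)] moving a balanced subword to another place, or multiplying it by an element of $\Ub_d$;
\item[(iii)] replacing a subword $[x]$ by $[-x]$;
\item[(iv)] replacing a letter $x$ by a certain word of length $8$ which has $[\lambda^2x]$ as a subword.
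\end{itemize}
\end{Lemma}
\begin{proof}
Part (i) holds because $\sigma(x,0)=(0,x)$.

Let $Z$ be balanced. Crossing a letter $a$ of parameter $s$ with the letters of $Z$ in turn gives
\begin{equation}\label{eq:pass}
(a,Z)\mapsto(sZ,a).
\end{equation}
So $Z$ can be moved freely, up to a power of $t$. To multiply it by $t_i$ with $i>m$, first move it to the end of the first $m$ positions. The strand $i$ carries the letter $0$. Bring it to the left of $Z$ by crossings $(x,0)\mapsto(0,x)$, and then return it by \eqref{eq:pass}. This pure braid multiplies $Z$ by $t_i$ and changes nothing else. Now move $Z$ back. Since these $t_i$ generate $\Ub_d$, part (ii) follows. Part (iii) follows from (ii) and $\sigma[x]=[-tx]$.

For (iv), inserting a zero and applying $\sigma^{\pm1}$ allows the substitutions
\[
x\to(tx,\lambda x),\qquad tx\to(-\lambda x,x),\qquad\text{and hence}\qquad x\to(-\lambda x,x,\lambda x).
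\]
With $y=\lambda x$ we obtain
\[
x\to(tx,y)\to(t^2x,ty,y)\to(t^2x,-\lambda y,y,y)\to(t^2x,-\lambda y,\,-\lambda y,y,\lambda y,\,-\lambda y,y,\lambda y).
\]
The fifth and sixth letters form $[\lambda y]=[\lambda^2x]$.
\end{proof}

\subsection{The cost of a word}

\begin{Definition}
A \emph{frame} for a balanced word $Z$ is a word $F$, with first letter in $\Ub_d$ and last letter in $-\Ub_d$, such that the concatenation $(F,Z)$ is a root. The \emph{cost} $c(Z)$ is the least length of a frame for $Z$, or $\infty$ if there is none. For $x\in\Oc$ we put $c(x)=c([x])$.
\end{Definition}

A frame is balanced. By Lemma~\ref{lm:moves}(ii), we may normalize either its first letter to be $1$, or its last letter to be $-1$. Operations (i)--(iv) inside $Z$ preserve the frames of $Z$. In particular $c(\pm\zeta x)=c(x)$ for $\zeta\in\Ub_d$. Also $c(0)\leq2$.

The word $(t,\lambda,-1)$ is a root. Apply (iv) to its middle letter, and move the resulting subword $[\lambda^3]$ to the end. This shows that
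\begin{equation}\label{eq:seed}
[\lambda^3]\text{ has a frame }F_*\text{ of length }8\text{ with first letter }t.
\end{equation}

\begin{Lemma}\label{lm:cost}
Let $Z$ and $Z'$ be balanced words.
\begin{itemize}
\item[(a)] If $Z'$ is a subword of $Z$, then $c(Z')\leq c(Z)+|Z|$.
\item[(b)] If $x$ is a letter of $Z$, then $c(\lambda^2x)\leq c(Z)+|Z|+7$.
\item[(c)] If $|Z|=|Z'|$ and $\omega(Z,Z')=0$, then $c(Z+Z')\leq c(Z)+c(Z')$. Consequently, the cost of a concatenation of balanced words is at most the sum of their costs.
\item[(d)] If $|Z|=|Z'|$, then $c(Z+Z')\leq2c(Z)+c(Z')+c(-Z')+2|Z|$. In particular, $c(x+y)\leq2c(x)+2c(y)+4$.
\end{itemize}
\end{Lemma}
\begin{proof}
For (a), move $Z'$ to the end. The rest of $Z$ is balanced, and we move it into the interior of the frame. Part (b) follows from (a) and Lemma~\ref{lm:moves}(iv).

For (c), take frames $(H,-1)$ for $Z$ and $(1,H')$ for $Z'$. Inserting zeros, we obtain the roots
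\[
w=(H,-1,0,Z),\qquad v=(0,1,H',Z'),
\]
where $0$ stands for a block of zeros, and the two frames overlap in one position. By \eqref{eq:orth} and the definition of $\omega$, we have $\omega(w,v)=-1/\lambda+\omega(Z,Z')=-1/\lambda$. Hence
\begin{equation}\label{eq:join}
r_v(w)=w+v=(H,0,H',Z+Z')
\end{equation}
is a root. For a concatenation, apply this to $(Z,0)$ and $(0,Z')$.

For (d), the words $(Z,Z)$ and $(Z',-Z')$ are orthogonal, and their sum has $Z+Z'$ as a subword. So (d) follows from (c) and (a).
\end{proof}

\subsection{The exchange property}
Addition increases the cost. The next result brings it down again, because its conclusion does not involve the frame of $Z$.

\begin{Proposition}\label{prop:exchange}
Let $Z_0$ and $Z$ be balanced words of finite cost with $\omega(Z,Z)=\omega(Z_0,Z_0)$, and let $(H,-1)$ be a frame for $Z_0$. Then $(H,-H,Z,-Z)$ is a root. Moreover,
\[
c(Z)\leq2c(Z_0)+|Z|.
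\]
\end{Proposition}
\begin{proof}
The letters of $H$ have sum $1$. Computing the norm of the root $(H,-1,Z_0)$, we get
\[
\frac{1+t}\lambda=\omega(H,H)+\frac1\lambda-1+\omega(Z_0,Z_0).
\]
Therefore $\omega(H,H)+\omega(Z,Z)=1/\lambda$.

Let $(1,H')$ be a frame for $Z$. By \eqref{eq:join}, the word $(H,J,Z)$ is a root, where $J=(H',Z_0)$. Inserting zeros in two ways gives the roots
\[
w=(H,0,J,Z,0),\qquad w'=(0,H,J,0,Z).
\]
Their difference is $(H,-H,0,Z,-Z)$. By \eqref{eq:orth} and the definition of $\omega$,
\[
\omega(w,w-w')=\omega(H,H)+\omega(Z,Z)=1/\lambda .
\]
Hence $\lambda\,\omega(w,w')=(1+t)-1=t$. By \eqref{eq:refl}, $r_{w'}^{-1}(w)=w-w'$ is a root. Deleting zeros proves the first assertion.

The first letter of $-H$ lies in $-\Ub_d$. Move it to the end of $-H$ by the maps $\sigma^{-1}(a,b)=(b+(1-\bar t)a,\ \bar ta)$, which only multiply it by powers of $t$. This turns $(H,-H)$ into a frame of length $2|H|$. Moving $-Z$ into its interior gives a frame for $Z$ of length $2|H|+|Z|$.
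\end{proof}

\begin{Corollary}\label{cor:squares}
Let $y_1,\dots,y_p$ and $z_1,\dots,z_l$ be elements of $\Oc$ of finite cost such that $\sum|y_i|^2=\sum|z_j|^2$. Then
\[
c(y_i)\leq2\sum_jc(z_j)+4p\qquad\text{for every }i.
\]
\end{Corollary}
\begin{proof}
The words $Z=([y_1],\dots,[y_p])$ and $Z_0=([z_1],\dots,[z_l])$ have the same norm, namely $\frac{1+t}\lambda\sum|y_i|^2$. Apply Lemma~\ref{lm:cost}(c), Proposition~\ref{prop:exchange} and Lemma~\ref{lm:cost}(a).
\end{proof}

\section{Elements of bounded cost}\label{sec:cost}

We use Corollary~\ref{cor:squares} in three inductions: on the size of an integer, on the degree of a polynomial, and on the length of a braid. Put $L=110$.

\subsection{Integers}
The right-hand sides for Corollary~\ref{cor:squares} come from the double angle formula.

\begin{Lemma}\label{lm:double}
There are non-zero elements $\alpha_0,\alpha_1,\dots$ of $\Oc$ such that, for all $j\geq0$ and $x\in\Oc$,
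\[
c(2^j\alpha_j)\leq25,\qquad c(x\alpha_{j+1})\leq c(x\alpha_j)+10.
\]
\end{Lemma}
\begin{proof}
Consider the orthogonal words $f=(F_*,0,0)$ and $g=(0,\dots,0,1,-1)$ of length $10$, and the module $P=\Oc f\oplus\Oc g$. By \eqref{eq:seed}, $v=f+\lambda^3g$ is a root. Let $D$ be the reflection of $P$ with $Df=f$ and $Dg=-g$.

The isometries $r_v^{\pm1}$ and $D$ of $P$ take a word with a frame $F$ to a word with the same frame. For $D$, this is Lemma~\ref{lm:moves}(iii). For $r_v^{\pm1}$, use the reflection in the root $(0,v)$, which fixes $(F,0)$ by \eqref{eq:orth}.

Put $\gamma_0=r_v$ and $\gamma_{j+1}=\gamma_jD\gamma_j^{-1}$, and write $u_j=\gamma_jg=\phi_jf+\theta_jg$. Then
\[
\phi_0=-(1+t)\bar\lambda^3,\qquad\theta_0=1-(1+t)|\lambda|^6 .
\]
Both are non-zero because $t$ is not real. Since $\gamma_{j+1}$ is the reflection of order two in $u_j$, we have $u_{j+1}=g-2\bar\theta_ju_j$. Thus
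\[
\phi_{j+1}=-2\bar\theta_j\phi_j,\qquad\theta_{j+1}=1-2|\theta_j|^2 .
\]
For $j\geq1$, the element $\theta_j$ is real, and it is non-zero because $1/2\notin\Oc$.

For all $y\in\Oc$ we have $c(yu_j)=c(\gamma_j(yg))\leq c(y)$. The word $yu_j$ ends with $[y\theta_j]$, so $c(y\theta_j)\leq c(y)+10$. Its first letter is $ty\phi_j$. Taking $y=\lambda^3$ in Lemma~\ref{lm:cost}(b), we get $c(\lambda^5\phi_j)\leq25$. Now put $\alpha_j=\lambda^5\phi_1\theta_1\cdots\theta_j$. Then $\alpha_{j+1}=\theta_{j+1}\alpha_j$ and $2^j\alpha_j=\pm\lambda^5\phi_{j+1}$.
\end{proof}

\begin{Lemma}\label{lm:integers}
If $a\in\Z$ and $|a|\leq2^j$, then $c(a\alpha_j)\leq L$.
\end{Lemma}
\begin{proof}
This is clear for $j=0$. Assume it for $j$. An integer $b$ with $|b|\leq2^{j+1}$ is a sum of two integers of absolute value at most $2^j$. By Lemmas~\ref{lm:cost}(d) and~\ref{lm:double}, $c(b\alpha_{j+1})\leq4L+14$.

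If $|a|\leq2^{j+1}$, Lagrange's theorem gives $4^{j+1}=a^2+b_1^2+\dots+b_4^2$. Multiply by $|\alpha_{j+1}|^2$, and apply Corollary~\ref{cor:squares} with $z_1=2^{j+1}\alpha_{j+1}$. We get $c(a\alpha_{j+1})\leq50+20\leq L$.
\end{proof}

\subsection{Finite sets}
Pourchet \cite{Pou} proved that a polynomial in $\Q[x]$ which is non-negative on $\R$ is a sum of five squares in $\Q[x]$. We need a version on the circle.

\begin{Lemma}\label{lm:pourchet}
Let $P\in\Q[z]$ have degree at most $D$, and let $Q$ be an integer with $Q\geq|P|^2$ on the unit circle. Then there are $Y_1,\dots,Y_{10}\in\Q[z]$ of degree at most $D$ such that $Q=|P|^2+\sum|Y_i|^2$ on the unit circle.
\end{Lemma}
\begin{proof}
Put $z=(1+\imath x)/(1-\imath x)$ with $x$ real. Then $(1+x^2)^D(Q-|P(z)|^2)$ is a non-negative polynomial in $\Q[x]$ of degree at most $2D$. Write it as $\sum_{i=1}^5p_i^2$, where necessarily $\deg p_i\leq D$. We have $1/(1-\imath x)=(1+z)/2$ and $x/(1-\imath x)=(z-1)/2\imath$. Hence
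\[
\frac{p_i(x)}{(1-\imath x)^{D}}=A_i(z)+\imath B_i(z),
\]
with $A_i,B_i\in\Q[z]$ of degree at most $D$. Thus $Q-|P|^2=\sum|A_i+\imath B_i|^2$. Averaging this identity at $z$ and $\bar z$ gives $Q-|P|^2=\sum(|A_i|^2+|B_i|^2)$.
\end{proof}

\begin{Proposition}\label{prop:finite}
For every finite subset $E\subset\Oc$ there is a non-zero $\alpha\in\Oc$ such that $c(\alpha x)\leq L$ for all $x\in E$.
\end{Proposition}
\begin{proof}
Call $x\in\Oc$ \emph{stable} if $c(x\alpha_j)\leq L$ for all large $j$. We claim that for every $P\in\Q[z]$ there is an integer $N\geq1$ such that $aP(q)$ lies in $\Oc$ and is stable for all $a\in N\Z$. The proposition follows by taking $\alpha=N\alpha_j$, with a common $N$ and a large $j$.

We use induction on $D=\deg P$. The constant case is Lemma~\ref{lm:integers}. For $D\geq1$, choose $Q$ and $Y_1,\dots,Y_{10}$ as in Lemma~\ref{lm:pourchet}, and put $Y_0=P$. Write $Y_i=A_i+zB_i$ with $\deg A_i,\deg B_i<D$. Choose $N$ for which the claim holds for all the $A_i$ and $B_i$, and let $a\in N\Z$.

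For large $j$, Lemma~\ref{lm:cost}(d) gives $c(aY_i(q)\alpha_j)\leq4L+4$. If also $4^j\geq a^2Q$, then
\[
4^j=\sum_{i=0}^{10}|aY_i(q)|^2+b_1^2+\dots+b_4^2
\]
with integers $b_i$, and $c(b_i\alpha_j)\leq L$ by Lemma~\ref{lm:integers}. Corollary~\ref{cor:squares} gives $c(aP(q)\alpha_j)\leq50+60=L$.
\end{proof}

\subsection{Sets which are unbounded at the indefinite places}
Let $W\subset V$ be the span of $g_1,\dots,g_{29}$. Since $t^{30}\neq1$, it is large by Lemma~\ref{lm:large}. Let $S$ be the set of embeddings of $K$ at which $W$ is definite.

The braid group $\mathrm B_{30}$ acts on $W$. For $\gamma\in\mathrm B_{30}$, let $z_1(\gamma),\dots,z_{871}(\gamma)$ be the number $1$ together with the letters of the $29$ words $\gamma g_j$, each of length $30$. Put
\[
N(\gamma)=\sum_l|z_l(\gamma)|^2 .
\]
At every embedding we have $N(\gamma)\geq1$. We also have $N(\sigma_i^{\pm1}\gamma)\leq9N(\gamma)$, since $\sigma_i^{\pm1}$ has operator norm less than $3$ on $\C^{30}$.

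\begin{Lemma}\label{lm:unbounded}
There is a sequence $(\gamma_l)$ in $\mathrm B_{30}$ such that $\tau N(\gamma_l)\to\infty$ for every $\tau\notin S$.
\end{Lemma}
\begin{proof}
At each embedding the action on $W\otimes\C$ is irreducible. Indeed, a non-zero invariant subspace is not orthogonal to every $g_i$, so by \eqref{eq:half} it contains one $g_i$, and then all of them. A bounded irreducible group preserves a definite form, and this form is proportional to $\omega$ by Schur's lemma. So the image is unbounded at each $\tau\notin S$.

Choose $(\gamma_l)$ tending to infinity on a maximal set $S'$ of embeddings, and suppose that there is some $\tau\notin S\cup S'$. By maximality $(\gamma_l)$ is bounded at $\tau$. Let $(\delta_l)$ tend to infinity at $\tau$. If $p(l)$ grows fast enough, then $\gamma_{p(l)}\delta_l$ tends to infinity on $S'\cup\{\tau\}$, a contradiction.
\end{proof}

A theorem of Hsia, Kitaoka and Kneser \cite{HKK} states that a totally positive definite integral quadratic form in at least five variables, over a totally real field, represents every locally represented integer whose conjugates are all large enough. For an integer $u$ of $K^+$, the element $4u=(u+1)^2-(u-1)^2$ is a sum of five squares at every finite place, because $-1$ is a sum of four squares in every $\Z_p$. So there is a constant $c_d$ such that
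\begin{equation}\label{eq:hkk}
\text{if all conjugates of $u$ are at least $c_d$, then $4u$ is a sum of five squares in $\Oc\cap\R$.}
\end{equation}
The dependence of $c_d$ on $d$ is harmless, since Proposition~\ref{prop:finite} allows any finite set.

\begin{Proposition}\label{prop:model}
Put $L'=1742(L+37)+36$. There is a non-zero $\beta\in\Oc$ such that $c(\beta x)\leq L'$ for every $x\in\Oc$ with $|\tau x|\leq1$ for all $\tau\in S$.
\end{Proposition}
\begin{proof}
Fix an even integer $R\geq60d$ with $3R^2/16\geq c_d$, and define the finite sets
\[
\Bc_\gamma=\Bigl\{x\in\Oc:\ |\tau x|\leq\tfrac14R\sqrt{\tau N(\gamma)}\ \text{ for all }\tau\Bigr\}.
\]
By Lemma~\ref{lm:unbounded}, every $x$ as in the statement lies in some $\Bc_\gamma$.

Take $\alpha$ from Proposition~\ref{prop:finite} for $E=\Bc_1\cup\{R\}$, and put $\beta=\lambda^2\alpha$. Each word $\alpha R\,\gamma g_j$ has cost at most $L$, since it is obtained from $[\alpha R]$ by Lemma~\ref{lm:moves}(i). By Lemma~\ref{lm:cost}(b),
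\begin{equation}\label{eq:supply}
c\bigl(\beta R\,z_l(\gamma)\bigr)\leq L+37\qquad\text{for all }\gamma\text{ and }l,
\end{equation}
and $c(\beta x)\leq L+9$ for $x\in\Bc_1$.

We show by induction on the length of $\gamma$ that $c(\beta x)\leq L'$ for all $x\in\Bc_\gamma$. Assume this for $\gamma$, and let $\gamma'=\sigma_i^{\pm1}\gamma$ and $x\in\Bc_{\gamma'}$. All conjugates of $R^2N(\gamma')/4-|x|^2$ are at least $3R^2/16$. By \eqref{eq:hkk},
\begin{equation}\label{eq:nine}
R^2N(\gamma')=\sum_{i=1}^9|y_i|^2,\qquad y_i\in\Oc,\quad y_1=y_2=y_3=y_4=x .
\end{equation}
At every embedding, $|y_i|\leq R\sqrt{N(\gamma')}\leq3R\sqrt{N(\gamma)}$.

Round the coordinates of $y_i/15$ in the power basis of $\Oc$. This gives $a_i\in\Oc$ with $|a_i-y_i/15|\leq d$ at every embedding. As $R\geq60d$, both $a_i$ and $y_i-15a_i$ lie in $\Bc_\gamma$. So $y_i$ is a sum of $16$ elements of $\Bc_\gamma$, and Lemma~\ref{lm:cost}(d) gives $c(\beta y_i)\leq256(L'+2)$.

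Now multiply \eqref{eq:nine} by $|\beta|^2$, and apply Corollary~\ref{cor:squares} with \eqref{eq:supply}. We get $c(\beta x)\leq2\cdot871(L+37)+36=L'$.
\end{proof}

\section{Proof of arithmeticity}\label{sec:proof}

\subsection{An invariant family of reflections}\label{ss:reflections}

\begin{Proposition}\label{prop:core}
Assume \eqref{eq:hyp} with $m\geq m_1$. Then $\Gamma$ is full on a large subspace of $V$.
\end{Proposition}
\begin{proof}
Let $\Lambda$ be the group of unitary maps of $W$ which preserve $W\cap\Oc^n$. It is bounded at every $\tau\in S$, and $S$ is not the set of all embeddings. By Minkowski's theorem, there is a non-zero $x_0\in\Oc$ so small at $S$ that, for every $h\in\Lambda$, the coordinates of $x_0hg_1$ in the basis $(g_i)$ have absolute value at most $1$ at $S$.

Put $Z_h=\beta x_0\,hg_1$, a balanced word of length $30$. Write $Z_h=Z^{\rm o}+Z^{\rm e}$, separating the basis vectors $g_i$ with $i$ odd from those with $i$ even. Apart from zeros, each of $\pm Z^{\rm o}$ and $\pm Z^{\rm e}$ is a concatenation of at most $15$ words $[\beta x]$ to which Proposition~\ref{prop:model} applies. By Lemma~\ref{lm:cost}(c) and (d), $c(Z_h)\leq60L'+60$.

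All the words $Z_h$ have the same norm. Fix a frame $(H,-1)$ of least length for $Z_1$. By Proposition~\ref{prop:exchange},
\[
v_h=(H,-H,Z_h,-Z_h)\quad\text{is a root for every }h\in\Lambda .
\]
Put $a=(H,-H,0,0)$ and $W'=\{(0,0,u,-u):u\in W\}$. The space $W'$ is orthogonal to $a$. It is a copy of $W$ with the form doubled, so it is large. Computing the norm of $v_1$ gives
\[
\omega(a,a)=\frac{1+t}\lambda\bigl(1-2|\beta x_0|^2\bigr)\neq0 .
\]
Hence $U=Ka\oplus W'$ is non-degenerate and large.

Let $M\subset\hat\Gamma$ be generated by the reflections $r_{v_h}$, $h\in\Lambda$. It acts trivially on $U^\perp$. It is infinite, because the orbit $\Lambda g_1$ is infinite by Borel's density theorem, and distinct $v_h$ span distinct lines.

Let $\Lambda$ act on $U$ by fixing $a$, and through its action on $W'\simeq W$. It permutes the $v_h$, so it normalizes $M$. The group $\Delta=M\Lambda$ preserves $U\cap\Oc^n=\Oc a\oplus(W'\cap\Oc^n)$, and it is full on $W'$. It contains $r_{v_1}$, and both components of $v_1$ are non-isotropic. By Proposition~\ref{prop:step}, $\Delta\cap\SU(U)$ is an arithmetic subgroup of $\SU(U)$.

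The generators of $M$ have determinant $-t$, which has finite order. So $M\cap\SU(U)$ is an infinite normal subgroup of $\Delta\cap\SU(U)$. By (C), it has finite index. Therefore $\hat\Gamma$ is full on $U$, and so is $\Gamma$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:blocks}}
Put $m=m_1$ and $m_0=2m+1$.

Suppose first that $d\mid k_1+\dots+k_n$. Renumber so that $n\in I_{m_0}$. By \cite[Theorems 2.2 and 2.5]{MN}, the classes $g_1,\dots,g_{n-2}$ form a basis of $H^1(\hX)_q$, and $\PB_{n-1}$ acts on it by the representation attached to $(k_1,\dots,k_{n-1})$. It is enough to treat this smaller group, so we delete the index $n$.

In all cases we may now assume that $t_1\cdots t_n\neq1$, and we keep the sets $I_1,\dots,I_{2m}$. Put $J=I_1\cup\dots\cup I_m$. The $t_i$ with $i\notin J$ generate $\Ub_d$. This follows from (ii), since the product of the $t_i$ over $I_{m+1}$ is $q^s$. By Corollary~\ref{cor:up} and Lemma~\ref{lm:merge}, it is enough to find a sequence of mergers after which the group is full on a large subspace.

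\emph{Case 1: no non-empty subset of $J$ has sum divisible by $d$.} We can merge each of $I_1,\dots,I_m$ into one strand, of parameter $t=q^s$, because no partial product equals $1$. Considering $I_1\cup\dots\cup I_{30}$, we see that $t^{30}\neq1$. So the merged sequence satisfies \eqref{eq:hyp}, and Proposition~\ref{prop:core} applies.

\emph{Case 2: some non-empty $I\subset J$ has sum divisible by $d$.} Take $I$ minimal. Then we can merge all but one of its elements into one strand. We obtain exponents $(k'_1,\dots,k'_{n'})$ with
\[
k'_1+k'_2=d,\qquad\gcd(d,k'_3,\dots,k'_{n'})=1,\qquad n'\geq m\geq30 .
\]
By \cite[Theorem 3]{MN}, the first two conditions imply arithmeticity when $n'\geq5$, provided that $2<\sum k'_i/d<n'-2$ if $d\in\{3,4,6\}$. This proviso holds because $n'\geq30$. So the merged group is full on the whole merged space, which is large by Lemma~\ref{lm:large}.\qed

\subsection{Proof of Theorem~\ref{th:log}}
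A \emph{sunflower} with $p$ petals is a family of $p$ distinct sets whose pairwise intersections are all equal. We use the bound of Alweiss, Lovett, Wu and Zhang \cite{ALWZ}, in the form proved in \cite{BCW}. There is an absolute constant $C_0$ such that, for $p,w\geq2$, every family of at least $(C_0\,p\log w)^w$ sets of size $w$ contains a sunflower with $p$ petals.

Put $w=\lceil\log_2B\rceil\geq2$. There is a set $I_0$ of at most $w+1$ indices with $\gcd(d,\{k_i:i\in I_0\})=1$. Indeed, the first index makes the gcd at most $B$, and each further index can be chosen so as to at least halve it. Let $n_1=n-|I_0|$.

For a set $I$ of $w$ indices outside $I_0$, the sum $\sum_{i\in I}k_i$ takes at most $wB\leq4^w$ values. So at least $\binom{n_1}w4^{-w}\geq(n_1/4w)^w$ of these sets have the same sum. If $C$ is large enough, the hypothesis gives $n_1\geq4C_0m_0\,w\log w$. Then $m_0$ of these sets form a sunflower.

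Removing their common intersection, we obtain $m_0$ disjoint non-empty sets with equal sums. They avoid $I_0$, so Theorem~\ref{th:blocks} applies.\qed

\subsection{Proof of Corollary~\ref{cor:main}}
For (a), the signature formula \cite[Theorem 2.1]{MN} shows that the form is definite for $q=e^{-2\pi\imath/d}$. So the unitary group is anisotropic over $K^+$, and its arithmetic subgroups are cocompact by Godement's criterion.

For (b), the group in question is the image $M$ of the kernel of $\PB_n\to\PB_{n-1}$. It is normal in the arithmetic group $\rho_q(\PB_n)$, and it contains the non-scalar element $\rho_q(\alpha_{n-1,n})$. If $M$ were finite, it would be centralized by a subgroup of finite index, and so would consist of scalars. Hence $M$ is infinite, and it has finite index by (C).\qed

\end{document}
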